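\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Rank}{\textsf{Rank}}

\title{Beyond the Next-to-Shortest Path:\\ $k$-th Shortest Lengths and Long Detours in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
List the distinct lengths of the simple $s\to t$ paths of a positively weighted directed graph in increasing order. Chen, Wein and Zhang showed that a path of the second length can be found in $O(n^4m^3\log n)$ time, and Li lowered this to $O(n^3(m+n\log n))$. We show that a path of the $k$-th length can be found in polynomial time for every fixed $k$. For positive integer weights, we also find a shortest simple path of length at least $d(s,t)+k$ in $2^{O(k)}n^{O(1)}$ time. Hence \emph{Longest Detour} is fixed-parameter tractable on all directed graphs, which answers a question of Bez\'akov\'a, Curticapean, Dell and Fomin. Finally, we solve the original next-to-shortest path problem in $O(n^2m\log n)$ time.
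\end{abstract}

\section{Introduction}

Let $G$ be a directed graph with $n$ vertices, $m$ edges and positive edge weights, and let $\ell_1<\ell_2<\cdots$ be the distinct lengths of its simple $s\to t$ paths. The \emph{next-to-shortest path} problem asks for a path of length $\ell_2$. We study this problem and its extension to $\ell_k$. The obstacle is ties: exponentially many paths can share each length, so listing paths in order does not help.

The problem goes back to Lalgudi, Papaefthymiou and Potkonjak~\cite{LPP96}. It is NP-hard if edges of weight zero are allowed~\cite{LP97}. For positive weights, polynomial-time algorithms were found first for undirected graphs~\cite{KN04,Wu13} and then for planar directed graphs~\cite{WW15}. Chen, Wein and Zhang~\cite{CWZ25} settled the general directed case with an $O(n^4m^3\log n)$-time algorithm. The best bound we know of is $O(n^3(m+n\log n))$, due to Li~\cite{Li26}.

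Both of these algorithms stop at $\ell_2$. Their analysis shortens a hypothetical solution once and reaches a contradiction, and from $\ell_3$ on a single shorter path contradicts nothing. The limitation matters even in unweighted graphs. There, the \emph{Longest Detour} problem asks for a simple path of length at least $d(s,t)+k$. Its parameterized complexity on directed graphs was left open in~\cite{BCDF19}, and the question is raised again in~\cite{FGL23,JWZ24,CWZ25,Li26}. To our knowledge, no polynomial-time algorithm was known for $k=2$. This leads to the question:

\begin{center}
\emph{How far beyond the shortest length can simple paths in a directed graph be found efficiently?}
\end{center}

\subsection{Our Contribution}

Our main theorem extends the polynomial-time result of~\cite{CWZ25} from $k=2$ to every fixed $k$. All algorithms in this paper are deterministic.

\begin{theorem}\label{thm:rank}
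There are a computable function $f$ and an algorithm that, given a directed graph $G=(V,E,w)$ with $w:E\to\mathbb{R}_{>0}$, vertices $s,t$ and an integer $k\ge1$, runs in $O(n^{f(k)})$ time and outputs a simple $s\to t$ path of length $\ell_i$ for every $i\le k$ for which $\ell_i$ exists.
\end{theorem}

Unless $\mathrm{P}=\mathrm{NP}$, one can neither allow zero weights~\cite{LP97} nor make the time polynomial in $k$, since unit weights and $k=n$ capture Hamiltonian Path. For integer weights, Theorem~\ref{thm:rank} already solves Longest Detour in polynomial time for fixed $k$. A separate argument removes $k$ from the exponent of $n$.

\begin{theorem}\label{thm:detour}
Given a directed graph with positive integer weights, vertices $s,t$ and an integer $k\ge1$, one can find in $2^{O(k)}n^{O(1)}$ time a shortest simple $s\to t$ path among those of length at least $d(s,t)+k$, or report that there is none. In particular, Longest Detour is fixed-parameter tractable on directed graphs.
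\end{theorem}

We also improve the running time for the original problem.

\begin{theorem}\label{thm:fast}
A next-to-shortest path in a directed graph with positive real weights can be found, or shown not to exist, in $O(n^2m\log n)$ time.
\end{theorem}

This saves a factor of $n^2m^2$ over~\cite{CWZ25}, and a factor of at least $n/\log n$ over~\cite{Li26}.

Two gaps remain. When the shortest path is unique, Yen's algorithm~\cite{Yen71} finds $\ell_2$ with $n$ shortest-path computations. We use $n^2$, and we were not able to match Yen's bound in general. Also, our function $f$ comes from repeated use of Ramsey's theorem, and we do not know whether the problem in Theorem~\ref{thm:rank} is fixed-parameter tractable.

\subsection{Related Work}

\paragraph{Detours.} Longest Detour is fixed-parameter tractable on undirected graphs~\cite{BCDF19,AVWX23} and on planar directed graphs~\cite{FGL23,HMPS23}. Jacob, W{\l}odarczyk and Zehavi~\cite{JWZ24}, improving on~\cite{FGL23}, extended this to every class of directed graphs on which $2$-Disjoint Paths is polynomial. That problem is NP-hard on general directed graphs~\cite{FHW80}. The variant that asks for length exactly $d(s,t)+k$ is fixed-parameter tractable on all directed graphs~\cite{BCDF19}, and we use it as a subroutine.

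\paragraph{Disjoint shortest paths.} Cao, Qi and Wang~\cite{CQW26} and Amiri~\cite{Ami26} recently showed that any fixed number of disjoint shortest paths in a directed graph can be found in polynomial time. Our pieces of paths are shortest only after other pieces have been deleted, and we do not use these results.

\paragraph{Ideas that we reuse.} The general plan is that of~\cite{CWZ25}: guess a few vertices of a solution, so that any disjoint shortest paths through them avoid the rest of it. The recursion in Section~\ref{sec:algorithm} is modelled on Yen's deviation step~\cite{Yen71}. In Section~\ref{sec:detour}, analysing a shortest long path follows~\cite{FGL23,JWZ24}, the colorings are color coding~\cite{AYZ95,NSS95}, and the two splices in Section~\ref{sec:four} adapt the two final cases of~\cite{CWZ25}. Section~\ref{sec:fast} uses the rigidity lemma and the uncrossing argument of Li~\cite{Li26}.

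\subsection{Organization}

Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algorithm} derives Theorem~\ref{thm:rank} from a Key Lemma, which is proved in Section~\ref{sec:key}. Sections~\ref{sec:detour} and~\ref{sec:fast} prove Theorems~\ref{thm:detour} and~\ref{thm:fast}. They are independent of each other and of Sections~\ref{sec:algorithm} and~\ref{sec:key}.

\section{Technical Overview}\label{sec:overview}

Call an edge \emph{forward} if it lies on a shortest path from $s$. The forward edges form a directed acyclic graph (DAG).

\paragraph{The $k$-th length.} Let $P$ have length $\ell_k$, and let $F$ be its longest forward prefix. If we knew $F$, we could delete it, take the next edge of $P$, and recurse with $k-1$. There may be exponentially many candidates for $F$, and a wrong one may collide with the rest of $P$.

The Key Lemma says that $F$ can be cut into a bounded number of pieces, so that the part of the DAG between the ends of each piece meets $P$ in a bounded number of forward subpaths. We guess the ends of all these subpaths and solve one disjoint paths problem in the DAG. Any answer can be substituted into $P$.

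If the Key Lemma fails, then there are many \emph{tours}: forward paths that leave $F$, visit different parts of $P$, and return to $F$. From them we build $k+1$ simple paths with distinct lengths, none longer than $P$, which is impossible. If two tours interleave heavily along $P$, we zigzag between them a varying number of times. Otherwise Ramsey's theorem gives many tours that meet $P$ in separate places. We then enter $P$ through a varying tour and leave it through a fixed one.

\paragraph{Long detours.} A shortest long path has a nearly forward prefix $P_1$, a nearly forward suffix $P_2$, and an arbitrary middle part. A replacement for a piece of $P_1$ or $P_2$ can meet the middle part only where two things occur together: a connection from $P_2$ to $P_1$ through the middle part, and a connection from $P_1$ to $P_2$. We show that this cannot happen in four well-separated intervals of layers. So all replacements are safe, once we cut at $O(k)$ layers that form a constant number of groups. In those layers $P_1$ and $P_2$ have only $O(k)$ vertices, and color coding handles them.

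\paragraph{The faster algorithm.} Let $A$ be the end of the forward prefix of a next-to-shortest path. We show that a single further vertex $c$ determines a set that contains the suffix and misses the interior of the middle part. One shortest-path computation per pair $(A,c)$ then treats all possible suffixes at once.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Paths.} A \emph{path} is always simple and may consist of one vertex. A \emph{walk} may repeat vertices. \emph{Disjoint} means vertex-disjoint. We write $P[x,y]$ for a subpath, use a round bracket to omit an end, and write $\circ$ for concatenation. Weights are added and compared at unit cost. We delete all vertices that are unreachable from $s$ or cannot reach $t$, so $m\ge n-1$. We write $d(v)=d(s,v)$.

\paragraph{Excess.} The \emph{excess} of a walk $R$ from $x$ to $y$ is
\[
\ex(R)=w(R)+d(x)-d(y)\ge0.
\]
It is additive under concatenation, and an $s\to t$ path $R$ has length $d(t)+\ex(R)$. If $R$ has an edge, then $\ex(R)>d(x)-d(y)$. As in~\cite{CWZ25}, an edge is a \emph{forward-edge} if its excess is zero and a \emph{back-edge} otherwise. A walk is \emph{forward} if its excess is zero. The function $d$ increases strictly along a forward walk, so such a walk is a path. Every vertex is the end of a forward path from $s$.

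\paragraph{Tools.} We use three known results.

\begin{lemma}[Disjoint paths in a DAG]\label{lem:dag}
Consider a DAG with $n$ vertices and $m$ edges.
\begin{enumerate}[label=(\alph*),nosep]
\item Disjoint paths joining $q$ given pairs can be found, if they exist, in $n^{O(q)}$ time~\cite{FHW80}.
\item For $q=2$ this takes $O(n+m)$ time~\cite{Tho12}.
\item For fixed $t_1,t_2$, all pairs $(s_1,s_2)$ admitting disjoint $s_1\to t_1$ and $s_2\to t_2$ paths can be listed in $O(n(n+m))$ time~\cite{PS78,FHW80}; see also~\cite[Section~5]{Li26}.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{NSS95}]\label{lem:universal}
In $2^{O(q)}n^{O(1)}$ time one can construct a \emph{$q$-universal family} of red/blue colorings of an $n$-element set: every coloring of at most $q$ elements extends to a member of the family.
\end{lemma}

\begin{lemma}[\cite{BCDF19}]\label{lem:exact}
In an unweighted directed graph, an $x\to y$ path with exactly $d(x,y)+j$ edges can be found, if it exists, in $2^{O(j)}n^{O(1)}$ time.
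\end{lemma}

\section{Polynomial-time Algorithm for the \texorpdfstring{$k$}{k}-th Length}\label{sec:algorithm}

An $s\to t$ path has \emph{rank} $i$ if its length is $\ell_i$. Its \emph{forward prefix} is its longest initial subpath that is forward.

\begin{definition}[Window]
If $X$ is a forward $x\to y$ path, its \emph{window} $W(X)$ is the set of all vertices on forward $x\to y$ paths.
\end{definition}

A forward path with both ends in a window lies inside it. Hence any forward path meets a window in a subpath or not at all. If $X'$ is a subpath of $X$, then $W(X')\subseteq W(X)$. Disjoint subpaths of a forward path have windows with disjoint ranges of $d$.

\begin{lemma}[Key Lemma]\label{lem:key}
There is a computable nondecreasing function $g$ with the following property. Let $P$ be an $s\to t$ path of rank at most $k$. Then its forward prefix can be partitioned into subpaths $X_1,\dots,X_p$ so that the vertices of $P$ in $W(X_1)\cup\dots\cup W(X_p)$ are partitioned by at most $g(k)$ forward subpaths of $P$. Each of these lies in a single window $W(X_i)$, and they include $X_1,\dots,X_p$.
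\end{lemma}

The proof is in Section~\ref{sec:key}. The algorithm guesses the ends of these subpaths.

\begin{mdframed}
\textbf{Algorithm $\Rank(G;s,t,k)$}\\
\emph{Output:} one path of each of the $k$ smallest lengths that exist.
\begin{enumerate}[nosep]
\item If $t$ is unreachable, return nothing. Let $\mathcal C$ consist of one shortest $s\to t$ path. If $k=1$ or $s=t$, return $\mathcal C$.
\item Enumerate all $1\le p\le q\le g(k)$, all pairs $(x_1,y_1),\dots,(x_q,y_q)$ and all back-edges $(y_p,A')$, such that $x_1=s$ and $(y_i,x_{i+1})$ is a forward-edge for each $i<p$. For each choice:
\begin{enumerate}[label=(\roman*),nosep]
\item Find disjoint forward $x_i\to y_i$ paths $R_1,\dots,R_q$ by Lemma~\ref{lem:dag}(a). Skip the choice if there are none.
\item Join $R_1,\dots,R_p$ by the edges $(y_i,x_{i+1})$ into a path $F'$. Skip the choice if $F'$ contains $A'$ or $t$.
\item For each path $R$ returned by $\Rank(G-V(F');A',t,k-1)$, add $F'\circ(y_p,A')\circ R$ to $\mathcal C$.
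\end{enumerate}
\item Return one path of each of the $k$ smallest lengths in $\mathcal C$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:rank} (given Lemma~\ref{lem:key})]
Each call does $n^{O(g(k))}$ work and makes at most that many recursive calls. The depth is at most $k$, so the time is $n^{O(kg(k))}$. Every member of $\mathcal C$ is an $s\to t$ path. It remains to show, by induction on $k$, that if $P$ has rank $j$ with $2\le j\le k$, then $\mathcal C$ contains a path of length $w(P)$.

Take the iteration in which the pairs are the ends of the subpaths in Lemma~\ref{lem:key}, with $X_1,\dots,X_p$ first, and $(y_p,A')$ is the first back-edge of $P$. Step~(i) succeeds. Each $R_i$ has the same length as $P[x_i,y_i]$ and lies in the same window. The remaining vertices of $P$ lie in none of the windows. So replacing every $P[x_i,y_i]$ by $R_i$ gives a path $P''$ of length $w(P)$ that begins with $F'\circ(y_p,A')$.

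Every $A'\to t$ path in $G-V(F')$ extends by this prefix to an $s\to t$ path with a back-edge, whose length is not $\ell_1$. Therefore $P''[A',t]$ has rank at most $j-1$ in $G-V(F')$, and the recursive call returns a path of its length.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

Fix a path $P$ of rank at most $k$, with forward prefix $F$.

\subsection{Portions and Runs}

For $v\in P$, let $\phi(v)$ be the least length of an $s\to t$ path that begins with $P[s,v]$. The function $\phi$ is nondecreasing along $P$ and at most $w(P)$, so it takes at most $k$ values. Put $\Pi_0=F$, and partition the rest of $P$ into the maximal subpaths $\Pi_1,\dots,\Pi_r$ on which $\phi$ is constant. Then $r\le k$. We call $\Pi_0,\dots,\Pi_r$ the \emph{portions}. A \emph{run} is a maximal forward subpath of a portion. The runs partition $V(P)$, and $F$ is one of them.

\begin{lemma}\label{lem:heavy}
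For all $k$ and $N$ there is a computable number $\mu=\mu(k,N)$ with the following property. Let $1\le h\le r$, and let $X$ be a subpath of $F$ whose window meets at most $N$ runs of $\Pi_0,\dots,\Pi_{h-1}$. Then $X$ does not have $\mu$ disjoint subpaths whose windows each meet at least $\mu$ runs of $\Pi_h$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key} (given Lemma~\ref{lem:heavy})]
We show by induction on $h$ that $F$ can be partitioned into at most $M_h$ subpaths whose windows each meet at most $N_h$ runs of $\Pi_0,\dots,\Pi_h$. Here $M_h$ and $N_h$ depend only on $k$ and $h$, and $M_0=N_0=1$.

Let $X$ be a part at stage $h-1$, and let $\mu=\mu(k,N_{h-1})$. Call a subpath of $X$ \emph{heavy} if its window meets at least $\mu$ runs of $\Pi_h$. Repeatedly remove the shortest heavy prefix of what is left of $X$. By Lemma~\ref{lem:heavy} this happens fewer than $\mu$ times. Split the last vertex off each removed prefix. The window of a single vertex is that vertex, so $X$ is now partitioned into at most $2\mu$ subpaths, none heavy. We may take $M_h=2\mu M_{h-1}$ and $N_h=N_{h-1}+\mu$.

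At stage $r$, the nonempty intersections of runs with windows are the required subpaths. There are at most $M_kN_k$ of them.
\end{proof}

The rest of this section proves Lemma~\ref{lem:heavy}. Suppose that it fails, with $\mu$ sufficiently large in terms of $k$ and $N$. We will thin out a collection of size $\mu$ a few times, using only the pigeonhole principle and Ramsey's theorem, so the required $\mu$ is computable.

\subsection{Levels and Tours}

Let $u$ and $u'$ be the first and last vertices of $\Pi_h$, and let $P^-=P[s,u)$. Let $P'$ be a shortest $s\to t$ path among those that begin with $P[s,u']$, and put $Q=P'[u,t]$. Then $Q$ contains $\Pi_h$. Since $\phi(u)=\phi(u')$, the path $Q$ is a shortest $u\to t$ path in $G-V(P^-)$.

The \emph{level} of a vertex $v\in P'$ is $\kappa(v)=\ex(P'[s,v])$. Levels are nondecreasing along $P'$, and the vertices of one level form a forward subpath. A path \emph{hits} a set $I$ of reals if it contains a vertex $v$ \emph{of $Q$} with $\kappa(v)\in I$. We use two facts.

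\begin{enumerate}[label=(F\arabic*)]
\item\label{f:few} The $s\to t$ paths in which every back-edge is an edge of $P'$ have at most $k$ distinct excesses. Indeed, such a path has excess at most $\ex(P')\le\ex(P)$.
\item\label{f:mono} Along a forward path that avoids $P^-$, the levels of the vertices of $Q$ do not increase. Otherwise it would shorten $Q$ in $G-V(P^-)$.
\end{enumerate}

Take $\mu$ disjoint subpaths $F[x_i,y_i]$ of $X$ whose windows each meet at least $\mu$ runs of $\Pi_h$. In the $i$-th window choose a vertex $z_i\in\Pi_h$, using a different run for each $i$. The levels $\zeta_i=\kappa(z_i)$ are then distinct. Let $\gamma_i$ be a forward $x_i\to y_i$ path through $z_i$. We call it a \emph{tour}. The tours have disjoint ranges of $d$, and the words \emph{earlier} and \emph{later} for tours refer to this order.

Choose each half $\gamma_i[x_i,z_i]$ and $\gamma_i[z_i,y_i]$ to have as few edges outside the runs of $P^-$ as possible. Then each half meets each run of $P^-$ in a subpath or not at all, since otherwise we could reroute it along the run. It meets at most $N$ such runs. Hence deleting $V(P^-)$ from a tour leaves at most $2N$ subpaths, which we call \emph{passes}. Fact~\ref{f:mono} applies to each pass.

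Let $v_i$ be the last vertex along $Q$ that lies on $\gamma_i$. Then $F[s,x_i]\circ\gamma_i[x_i,v_i]\circ Q[v_i,t]$ is a path of excess $\kappa(t)-\kappa(v_i)$. By~\ref{f:few}, $\kappa(v_i)$ takes at most $k$ values. We keep only the tours with the most frequent value, $\kappa^*$. Their vertices $v_i$ lie on one forward subpath of $Q$, so we have:

\begin{enumerate}[label=(F\arabic*),resume]
\item\label{f:exit} The path $Q(v_i,t]$ avoids $\gamma_i$ and all earlier tours.
\end{enumerate}

\subsection{Two Tours Cannot Interleave}

\begin{lemma}\label{lem:interleave}
Let $L=(4k+2)^{2^{6N}}$. No two tours, other than the latest tour, both hit each of $L$ pairwise disjoint intervals.
\end{lemma}

\begin{proof}
Suppose that $\gamma_i$ and a later tour $\gamma_j$ do, and let $\gamma_l$ be the latest tour. Consider the forward path
\[
S=F[s,x_i]\circ\gamma_i\circ F[y_i,x_j]\circ\gamma_j\circ F[y_j,x_l]\circ\gamma_l[x_l,v_l].
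\]
It has at most $6N$ passes, the last of which is cut off at $v_l$.

Enlarge the intervals so that their union is an interval, and call them \emph{blocks}. Call a pass \emph{dense} if it hits every block, and \emph{absent} if it hits none. Treat the passes of $S$ one at a time. Given $c^2$ blocks, form $c$ groups of $c$ consecutive blocks. If the current pass hits every group, make the groups the new blocks. Otherwise keep only the blocks of a group that it misses. Either step preserves density and absence of the passes already treated. We end with at least $4k+2$ blocks, each hit by both $\gamma_i$ and $\gamma_j$, and every pass of $S$ is dense or absent.

Both $\gamma_i$ and $\gamma_j$ contain a dense pass. So the first dense pass $\sigma$ of $S$ differs from the last dense pass $\sigma'$. The final pass of $S$ ends at the maximum level $\kappa^*$, so by~\ref{f:mono} it hits only that level. It is therefore absent, and all blocks lie below $\kappa^*$.

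Pair consecutive blocks into \emph{zones} $I_1,\dots,I_{2k+1}$, numbered from the highest to the lowest. Both $\sigma$ and $\sigma'$ hit both blocks of a zone. So the part of $Q$ with levels in $I_a$ contains a subpath from $\sigma$ to $\sigma'$, and also one from $\sigma'$ to $\sigma$, with no internal vertex on $\sigma\cup\sigma'$. Let $R_a$ be a subpath of the first kind if $a$ is odd, and of the second kind if $a$ is even. For even $a$ the path $R_a$ ends at a smaller value of $d$ than it starts, so $\ex(R_a)>0$.

For $0\le p\le k$, consider the following walk. Follow $S$ to the start of $R_1$, then $R_1$, then $\sigma'$ to the start of $R_2$, then $R_2$, then $\sigma$ to the start of $R_3$, and so on. After $R_{2p+1}$, follow $S$ to $v_l$, and then $Q$ to $t$.

By~\ref{f:mono}, $\sigma$ and $\sigma'$ visit the zones in the order $I_1,I_2,\dots$, so the pieces of $S$ used here exist and are disjoint. The paths $R_a$ lie in different zones. Their interiors avoid $\sigma$ and $\sigma'$, and they avoid the parts of $S$ before $\sigma$ and after $\sigma'$, where all passes are absent. The path $Q(v_l,t]$ avoids $S$ by~\ref{f:exit}, and it avoids the zones. So the walk is a path. Its excess is
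\[
\ex(R_1)+\dots+\ex(R_{2p+1})+\kappa(t)-\kappa^*,
\]
which increases strictly with $p$. These $k+1$ values contradict~\ref{f:few}.
\end{proof}

\subsection{Final Analysis}

\paragraph{Separating the tours.} Discard the latest tour, and number the others so that $\zeta_1<\zeta_2<\cdots$. Give a triple $a<b<c$ color~1 if $\gamma_c$ hits $(\zeta_a,\zeta_b]$. Otherwise, give it color~2 if $\gamma_a$ hits $[\zeta_b,\zeta_c)$, and color~0 if not. By Ramsey's theorem we may pass to a large set of tours, renumbered $\gamma_1,\dots,\gamma_M$, in which all triples have one color.

In color~1, both $\gamma_{M-1}$ and $\gamma_M$ hit $(\zeta_a,\zeta_{a+1}]$ for all $a\le M-3$. In color~2, both $\gamma_1$ and $\gamma_2$ hit $[\zeta_b,\zeta_{b+1})$ for all $3\le b<M$. Lemma~\ref{lem:interleave} excludes both, so the color is~0.

Let $J=(\zeta_1,\zeta_M)$. For $1<i<M$, every level in $J$ hit by $\gamma_i$ lies in its \emph{territory} $J_i=(\zeta_{i-1},\zeta_{i+1})$. Keep only the tours with even $i<M$. Their territories are pairwise disjoint. Let $\alpha_i$ and $\beta_i$ be the first and last vertices along $Q$ that lie on $\gamma_i$ and have their level in $J_i$. They exist because of $z_i$.

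\paragraph{Finding two lanes.} Let $e_i$ be the first vertex of $Q$ on the pass that contains $\beta_i$, in the order of the pass. Let $u_i\in P^-$ be the vertex of $\gamma_i$ just before this pass. Then $P[s,u_i]\circ\gamma_i[u_i,e_i]\circ Q[e_i,t]$ is a path of excess $\kappa(u_i)+\kappa(t)-\kappa(e_i)$. The vertex $u_i$ lies in one of $N$ runs, so by~\ref{f:few} the level $\kappa(e_i)$ takes at most $kN$ values. Let $f_i\in P^-$ be the vertex of $\gamma_i$ just after the pass that contains $\alpha_i$. It too lies in one of $N$ runs.

Keep at least $4(k+2)+3$ tours for which $\kappa(e_i)$ has the same value $\kappa_1$ and $f_i$ lies in the same run. Several tours hit $\kappa_1$, so $\kappa_1\notin J$. By~\ref{f:mono}, $\kappa_1\ge\kappa(\beta_i)$. Hence $\kappa_1$ lies above all of $J$.

\paragraph{Building $k+1$ paths.} Among the remaining tours, let $\gamma_a$ be the earliest, $\gamma_b$ the second latest and $\gamma_c$ the latest. Their territories split the other tours into at most four groups, one of which has at least $k+2$ tours. Let $\gamma_i$ be the tour of this group with the highest territory. For every other tour $\gamma_j$ of the group, define
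\begin{align*}
E_j&=F[s,x_a]\circ\gamma_a[x_a,e_a]\circ Q[e_a,e_j]\circ\gamma_j[e_j,\beta_j],\\
D&=\gamma_i[\alpha_i,f_i]\circ P[f_i,f_b]\circ\gamma_b[f_b,y_b]\circ F[y_b,x_c]\circ\gamma_c[x_c,v_c].
\end{align*}
Both are forward paths, because $e_a,e_j$ share a level and $f_i,f_b$ share a run. We claim that
\[
E_j\circ Q[\beta_j,\alpha_i]\circ D\circ Q[v_c,t]
\]
is a path.
\begin{itemize}
\item ($E_j$ avoids $D$.) The part of $E_j$ up to $e_a$ has smaller values of $d$ than all of $D$. The part of $D$ from $f_b$ on has larger values of $d$ than all of $E_j$. The part of $E_j$ from $e_a$ on avoids $P^-$, and hence avoids $P[f_i,f_b]$. Finally, $\gamma_i[\alpha_i,f_i]$ avoids $\gamma_j$. It avoids $Q[e_a,e_j]$ because by~\ref{f:mono} it hits no level above $\kappa(\alpha_i)<\kappa_1$.
\item (The middle piece.) The levels of $Q[\beta_j,\alpha_i]$ lie in $J$ and outside $J_a\cup J_b\cup J_c$. So this piece avoids $P^-$, $Q[e_a,e_j]$, $\gamma_a$, $\gamma_b$ and $\gamma_c$. It meets $\gamma_j$ only in $\beta_j$ and $\gamma_i$ only in $\alpha_i$.
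\item (The last piece.) By~\ref{f:exit}, $Q(v_c,t]$ avoids all five tours. The other two subpaths of $Q$ end on these tours, so it avoids them too. It also avoids $P^-$.
\end{itemize}
This path has excess $\kappa(\alpha_i)-\kappa(\beta_j)+\kappa(t)-\kappa^*$. The levels $\kappa(\beta_j)$ lie in disjoint territories, so the choices of $j$ give at least $k+1$ distinct excesses. This contradicts~\ref{f:few} and proves Lemma~\ref{lem:heavy}. \qed

\section{Single-exponential Algorithm for Long Detours}\label{sec:detour}

In this section weights are positive integers, and an $s\to t$ path is \emph{long} if its excess is at least $k$. We give two procedures, for two cases. The algorithm runs both and returns the shortest long path that either one finds.

\subsection{Reduction to Layered Graphs}

Following~\cite{CWZ25}, we first ensure that every edge raises $d$ by at most one. Let $\lambda(v)$ be the number of distinct values of $d$ below $d(v)$. Replace each edge $(u,v)$, of excess $c$, by a path with $\max\{1,\lambda(v)-\lambda(u)\}$ edges and total weight $\lambda(v)-\lambda(u)+c$, in which all edges but the last have weight~$1$.

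All weights are positive: if $\lambda(v)\le\lambda(u)$, then $c\ge1+d(u)-d(v)\ge1+\lambda(u)-\lambda(v)$. The function $\lambda$, extended in unit steps along the new paths, has nonnegative reduced costs that vanish on the images of forward-edges. So it is the new distance from $s$. The $s\to t$ paths of the two graphs correspond, with equal excesses, and the new graph has size $O(nm)$.

We call $d(v)$ the \emph{layer} of $v$. A path cannot skip a layer on its way up. Moreover, a path of excess less than $k$ has the following two properties.
\begin{enumerate}[label=(L\arabic*)]
\item\label{l:order} After visiting a vertex $v$, it stays above layer $d(v)-k$.
\item\label{l:count} It has at most $r+k$ vertices in any interval of layers $[h,h+r]$.
\end{enumerate}

Fix a shortest long path $P$. Let $A$ be its last vertex with $w(P[s,A])+d(A,t)<d(t)+k$, and let $A'$ be the successor of $A$. Let $B$ be its first vertex with $\ex(P[B,t])<k$, and let $B'$ be the predecessor of $B$. Put $P_1=P[s,A]$ and $P_2=P[B,t]$. These two paths, and every shortest $A\to t$ path, have excess less than $k$. Let $Z$ be the set of vertices of $P$ strictly after $A$ and strictly before $B$.

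\begin{lemma}\label{lem:shortcut}
Let $z\in Z$.
\begin{enumerate}[label=(\alph*),nosep]
\item Every $s\to z$ walk that avoids $P_2$ is at least as long as $P[s,z]$.
\item Every $z\to t$ walk that avoids $P_1$ is at least as long as $P[z,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), extend a shorter walk along $P$ to $B'$, remove its cycles, and append $P[B',t]$. The result is a path shorter than $P$, and it is long because $\ex(P[B',t])\ge k$. For (b), a shorter walk similarly gives a path shorter than $P$ that begins with $P[s,A']$. Every such path is long by the choice of $A$.
\end{proof}

We say that the overlap is \emph{large} if $A$ precedes $B$ on $P$ and $d(B)\le d(A)-2k$. Otherwise it is \emph{small}.

\subsection{Small Overlap}

Here every vertex of $P_2\setminus P_1$ lies above layer $d(A)-3k$. This follows from~\ref{l:order} for $P_2$, applied at $A$ if $A\in P_2$ and at $B$ otherwise. Let $U$ be the set of vertices in layers $[d(A)-3k,\,d(A)+k]$. By~\ref{l:count}, $P_1\cup P_2$ has $O(k)$ vertices in $U$.

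Guess $A$, $A'$ and $\ex(P_1)$. Guess also a coloring, from an $O(k)$-universal family, in which $P_1\cap U$ is red and $(P_2\setminus P_1)\cap U$ is blue. Delete the blue vertices of $U$, and find an $s\to A$ path $Q_1$ of length exactly $w(P_1)$. To do so, delete the edges of excess at least $k$, subdivide the others (which have weight at most $k$) into unit edges, and apply Lemma~\ref{lem:exact} with a parameter less than $k$.

By~\ref{l:order}, $Q_1$ stays below layer $d(A)+k$, so it avoids $P_2\setminus P_1$. It also avoids $Z$. Indeed, if $Z\ne\emptyset$ then $P_2\setminus P_1=P_2$, and a vertex $z\in Q_1\cap Z$ would have $w(Q_1[s,z])\le w(P_1)<w(P[s,z])$, contrary to Lemma~\ref{lem:shortcut}(a). Thus $Q_1$ avoids $P[A',t]$.

Append to $Q_1$ the edge $(A,A')$ and a shortest $A'\to t$ path in $G-V(Q_1)$. The result is no longer than $P$, and it is long by the choice of $A$.

\subsection{Large Overlap}

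Let $M=[d(B)+10k,\,d(A)-10k]$, which may be empty. A path \emph{lies in} an interval if the layers of all its vertices do. If $z\in Z$ and $d(z)\in M$, then
\begin{equation}\label{eq:deep}
\ex(P[A,z])>10k\qquad\text{and}\qquad\ex(P[z,B])>10k.
\end{equation}

\begin{definition}
A \emph{bridge} is a path with at least one edge that lies in $M$, has excess less than $2k$, and meets $P_1\cup P_2$ exactly in its two ends. A \emph{sweep} is a bridge that meets $Z$. A \emph{drop} is a bridge from $P_1$ to $P_2$. An interval $I\subseteq M$ with integer ends is \emph{dangerous} if some sweep and some drop lie in $I$.
\end{definition}

\begin{lemma}\label{lem:sweep}
Every sweep goes from $P_2$ to $P_1$. In particular, drops avoid $Z$.
\end{lemma}

\begin{proof}
Let the sweep contain $z\in Z$. If it started on $P_1$, we would get an $s\to z$ walk of excess less than $3k$ that avoids $P_2$. If it ended on $P_2$, we would get a $z\to t$ walk of excess less than $3k$ that avoids $P_1$. Both contradict Lemma~\ref{lem:shortcut} and~\eqref{eq:deep}.
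\end{proof}

The next lemma is the core of this section. We prove it in Section~\ref{sec:four}.

\begin{lemma}\label{lem:four}
There are no four dangerous intervals $I_1,\dots,I_4$ with $\min I_{i+1}\ge\max I_i+k$ for $i=1,2,3$.
\end{lemma}

Call a layer in $M$ \emph{clean} if $P_1$ and $P_2$ each have exactly one vertex in it. Since $d(t)>d(A)-k$, both paths visit every layer in $M$. Each has excess less than $k$, so at most $2k-2$ layers of $M$ are not clean. A path $P_i$ stays strictly below a clean layer before its visit, and strictly above it afterwards.

\begin{lemma}\label{lem:slabs}
There are clean layers $h_1<\dots<h_{2p}$, with $0\le p\le4$, such that no \emph{slab} $[h_{2i-1},h_{2i}]$ is dangerous and only $O(k)$ layers of $[d(B)-k,\,d(A)+k]$ lie outside the slabs.
\end{lemma}

\begin{proof}
Let $r_1$ be the least upper end of a dangerous interval. Let $r_{i+1}$ be the least upper end of a dangerous interval that starts at $r_i+k$ or higher, as long as there is one. By Lemma~\ref{lem:four}, at most three numbers $r_i$ are defined. A dangerous interval $I$ meets $[r_i,r_i+k]$, where $i$ is largest with $r_i\le\max I$.

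Removing the intervals $[r_i,r_i+k]$ from $M$ leaves at most four intervals, and none of them contains a dangerous one. In each that has at least two clean layers, take the lowest and the highest clean layer as the ends of a slab. Only $O(k)$ layers are lost.
\end{proof}

\begin{lemma}\label{lem:slabalg}
Given $x,y$ in layer $h$ and $x',y'$ in layer $h'>h$, one can in $2^{O(k)}n^{O(1)}$ time either fail or return disjoint $x\to x'$ and $y\to y'$ paths whose internal vertices lie strictly between these layers. If $h$ and $h'$ are clean, $x,x'\in P_1$ and $y,y'\in P_2$, then the procedure succeeds with total length at most $w(P_1[x,x'])+w(P_2[y,y'])$.
\end{lemma}

\begin{proof}
Build an auxiliary DAG whose nodes are ordered pairs of distinct vertices in a common layer. Consider a node $(a,b)$, a node $(a',b')$ in a higher layer, and a coloring from a $6k$-universal family. Compute a shortest $a\to a'$ path with red internal vertices and a shortest $b\to b'$ path with blue internal vertices, using as internal vertices only those strictly between the two layers. If both exist, add an arc from $(a,b)$ to $(a',b')$ whose weight is their total length. Return the two paths given by a shortest route from $(x,y)$ to $(x',y')$. They are disjoint.

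Consecutive clean layers differ by at most $2k$. By~\ref{l:count}, $P_1$ and $P_2$ have at most $6k$ vertices between them. So the pairs of vertices of $P_1$ and $P_2$ in the clean layers form a route of at most the stated weight.
\end{proof}

\begin{mdframed}
\textbf{Procedure for large overlap}\\
Enumerate all $A,B$ with $d(B)\le d(A)-2k$, all $p\le4$, all layers $h_1<\dots<h_{2p}$, all distinct vertices $x_i,y_i$ in layer $h_i$, and all colorings from an $O(k)$-universal family. For each choice:
\begin{enumerate}[nosep]
\item Put $x_0=s$, $y_0=B$, $x_{2p+1}=A$, $y_{2p+1}=t$, $h_0=-\infty$ and $h_{2p+1}=+\infty$. Let $U$ be the set of vertices whose layer is in $[d(B)-k,\,d(A)+k]$ but in no slab.
\item For even $i$, find a shortest $x_i\to x_{i+1}$ path that uses no blue vertex of $U$, and a shortest $y_i\to y_{i+1}$ path that uses no red vertex of $U$. Allow only internal vertices strictly between layers $h_i$ and $h_{i+1}$.
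\item For odd $i$, find disjoint $x_i\to x_{i+1}$ and $y_i\to y_{i+1}$ paths by Lemma~\ref{lem:slabalg}.
\item Concatenate the pieces into an $s\to A$ walk $Q_1$ and a $B\to t$ walk $Q_2$. If these are disjoint paths, find a shortest $A\to B$ path $Q_0$ that avoids their other vertices, and record $Q_1\circ Q_0\circ Q_2$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:detour} (given Lemma~\ref{lem:four})]
Both procedures take $2^{O(k)}n^{O(1)}$ time, and small overlap was treated above. Every path recorded in Step~4 visits $A$ before $B$, so it is long.

Suppose that the overlap is large. Take the iteration with the true $A$ and $B$, the layers of Lemma~\ref{lem:slabs}, and $x_i\in P_1$, $y_i\in P_2$. By~\ref{l:count}, $P_1\cup P_2$ has $O(k)$ vertices in $U$, so we may assume that $P_1\cap U$ is red and $P_2\cap U$ is blue. Then Steps~2 and~3 succeed, and $w(Q_1)+w(Q_2)\le w(P_1)+w(P_2)$. It suffices to show that $Q_1$ and $Q_2$ are disjoint and avoid $Z$, because $P[A,B]$ is then a candidate for $Q_0$.

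\emph{Pieces from Step 2.} Each is no longer than the corresponding piece of $P_1$ or $P_2$. So the pieces of $Q_1$, like $P_1$, stay below layer $d(A)+k$. The pieces of $Q_2$, like $P_2$, stay above layer $d(B)-k$. Inside the slabs these pieces contain only the vertices $x_i$ and $y_i$, respectively. The coloring of $U$ therefore keeps the pieces of $Q_1$ away from $P_2$ and from the pieces of $Q_2$. Likewise, it keeps the pieces of $Q_2$ away from $P_1$.

Substituting one piece of $Q_1$ into $P_1$ gives a walk of length at most $w(P_1)$ that avoids $P_2$. By Lemma~\ref{lem:shortcut}(a), the piece avoids $Z$. For pieces of $Q_2$, use Lemma~\ref{lem:shortcut}(b) in the same way.

\emph{Pieces from Step 3.} The two pieces in a slab are disjoint, and their total excess is less than $2k$. Cut them into bridges at their vertices in $P_1\cup P_2$. Suppose that one of these bridges is a sweep. By Lemma~\ref{lem:sweep} it goes from $P_2$ to $P_1$. Its piece starts and ends on the same path $P_i$, so that piece also contains a drop. Then the slab is dangerous, a contradiction.

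Pieces with different indices lie in different ranges of layers, apart from shared ends. So $Q_1$ and $Q_2$ are disjoint paths that avoid $Z$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:four}}\label{sec:four}

Suppose that $I_1,\dots,I_4$ exist. For $i\in\{1,2,4\}$, let $\sigma_i$ be a sweep in $I_i$, from $b_i\in P_2$ to $a_i\in P_1$. Let $\delta$ be a drop in $I_3$, from $p\in P_1$ to $q\in P_2$.

Let $S_B$ be a forward $s\to B$ path, cut off at its first vertex $B^\circ$ on $P_2$. It lies in layers at most $d(B)$. A vertex $z\in Z$ in those layers has $\ex(P[s,z])>0$, so $S_B$ avoids $Z$ by Lemma~\ref{lem:shortcut}(a).

Let $S_A$ be the part of a shortest $A\to t$ path from its last vertex $A^\circ$ on $P_1$ onward. It has excess less than $k$, and it lies above layer $d(A)-k\ge d(B)+k$. A vertex $z\in Z$ in those layers has $\ex(P[z,t])>k$, so $S_A$ avoids $Z$ by Lemma~\ref{lem:shortcut}(b).

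By~\ref{l:order}, the vertices $a_1,a_2,p,a_4,A^\circ$ appear in this order on $P_1$, and $B^\circ,b_1,b_2,q,b_4$ appear in this order on $P_2$.

\paragraph{Step 1: for $i<j$, all of $Z\cap\sigma_i$ precedes all of $Z\cap\sigma_j$ on $P$.} Otherwise $P$ has a subpath from some $z'\in Z\cap\sigma_j$ to some $z\in Z\cap\sigma_i$ with no internal vertex on either sweep. Consider
\[
R=S_B\circ P_2[B^\circ,b_j]\circ\sigma_j[b_j,z']\circ P[z',z]\circ\sigma_i[z,a_i]\circ P_1[a_i,A^\circ]\circ S_A.
\]
\begin{itemize}
\item (Simple.) The five inner pieces meet only at their junctions. The path $S_B$ avoids $Z$, meets $P_2$ only in $B^\circ$, and lies below the sweeps, $P_1[a_i,A^\circ]$ and $S_A$. The path $S_A$ avoids $Z$, meets $P_1$ only in $A^\circ$, and lies above the sweeps and $P_2[B^\circ,b_j]$.
\item (Long.) We have $\ex(P[z',z])>d(z')-d(z)\ge k$.
\item (Shorter.) We have $\ex(R)<\ex(P[z',z])+7k$, while $\ex(P)>\ex(P[z',z])+10k$ by~\eqref{eq:deep}.
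\end{itemize}
This contradicts the choice of $P$.

\paragraph{Step 2.} In the order of $P$, let $z_1$ be the first vertex of $Z\cap\sigma_1$, let $z_2$ be the last of $Z\cap\sigma_2$, and let $z_4$ be the first of $Z\cap\sigma_4$. Consider
\begin{align*}
R={}&S_B\circ P_2[B^\circ,b_2]\circ\sigma_2[b_2,z_2]\circ P[z_2,z_4]\circ\sigma_4[z_4,a_4]\circ P_1[a_4,A]\\
&{}\circ P[A,z_1]\circ\sigma_1[z_1,a_1]\circ P_1[a_1,p]\circ\delta\circ P_2[q,t].
\end{align*}
\begin{itemize}
\item (Simple.) By Step~1, the paths $P[A,z_1]$ and $P[z_2,z_4]$ are disjoint, and they meet the three sweeps only in $z_1,z_2,z_4$. The drop avoids $Z$, and the four bridges lie in disjoint intervals. The two pieces of $P_1$ are disjoint, and so are the two pieces of $P_2$. The path $S_B$ avoids $Z$, meets $P_2$ only in $B^\circ$, and lies below the bridges and $P_1[a_1,A]$.
\item (Long.) The path $R$ contains $P[A,z_1]$, whose excess exceeds $10k$.
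\item (Shorter.) The pieces taken from $P$ use no edge of $P[z_4,B]$, whose excess exceeds $10k$. The bridges add less than $8k$.
\end{itemize}
This again contradicts the choice of $P$. \qed

\section{Faster Algorithm for the Next-to-Shortest Path}\label{sec:fast}

We return to positive real weights. A vertex is \emph{straight}, and an edge is \emph{tight}, if it lies on a shortest $s\to t$ path. A path is \emph{tight} if it lies in the DAG formed by these vertices and edges.

Fix a next-to-shortest path $P=P_1\circ P_0\circ P_2$. Here $P_1$ is its longest tight prefix, ending at $A$, and $P_2$ is its longest tight suffix, starting at $B$. The first and last edges of $P_0$ are not tight. Let $Z$ be the set of straight internal vertices of $P_0$.

\subsection{One Vertex Suffices}

The following lemma is from~\cite[Section~4]{Li26} and extends observations in~\cite{WW15,CWZ25}. We include the short proof.

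\begin{lemma}\label{lem:rigid}
\begin{enumerate}[label=(\alph*),nosep]
\item Let $u,v\in Z\cup\{A,B\}$, with $u$ before $v$ on $P_0$ and $(u,v)\ne(A,B)$. If there are disjoint tight $s\to u$ and $v\to t$ paths that meet $P_0[u,v]$ only in $u$ and $v$, then $P_0[u,v]$ is tight.
\item A tight $s\to A$ path that avoids $Z$ meets every tight path from $Z$ to $t$.
\item A tight $B\to t$ path that avoids $Z$ meets every tight path from $s$ to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the three paths concatenate to an $s\to t$ path. It is shorter than $P$, because at least one of $P[s,u]$ and $P[v,t]$ joins straight vertices without being tight. So it is a shortest path.

If (b) fails, start the second path at its last vertex $z$ in $Z$. Then (a) shows that $P_0[A,z]$ is tight, which is false. Part (c) is symmetric.
\end{proof}

Li shows that a feasible prefix through a suitable \emph{edge} avoids $Z$. We need a statement about a single \emph{vertex} that covers all tight paths leaving $Z$. The barrier $\tau$ and the exchange of tails in its proof are taken from Li's uncrossing lemma.

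\begin{lemma}\label{lem:vertex}
There is a vertex $c\in P_1$ such that every tight $c\to A$ path meets every tight path from $Z$ to $t$.
\end{lemma}

\begin{proof}
If $Z=\emptyset$, take $c=s$. Otherwise, let $c$ be the first vertex of $P_1$ that is reachable from $Z$ by a tight path. It exists by Lemma~\ref{lem:rigid}(b).

Suppose that a tight $c\to A$ path $L$ is disjoint from a tight path $R$ from $Z$ to $t$. We may assume that only the first vertex of $R$ is in $Z$. By Lemma~\ref{lem:rigid}(b), $R$ meets $P_1$. Its first vertex $a$ on $P_1$ lies in $P_1(c,A)$. Let $z$ be the first vertex of $Z$ along $P_0$ that has a tight path $\pi$ to $c$. Put
\[
\tau=\pi\circ P_1[c,a]\circ R[a,t].
\]
This tight path meets $P_0[A,z]$ only in $z$.

We claim that every tight $s\to A$ path meets $\tau$. Otherwise, let $u$ be the first vertex of such a path on $P_0[A,z]$. By Lemma~\ref{lem:rigid}(a), $P_0[u,z]$ is tight. So $u\ne A$, and $u$ is a vertex of $Z$ before $z$ with a tight path to $c$, a contradiction.

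The path $\pi$ meets $P_1$ only in $c$. It avoids $P_2$, since otherwise there would be a tight path from $z$ to $t$ that avoids $P_1$. So the first vertex $q$ of $P_2$ on $\tau$ lies on $R[a,t]$. Let $b$ be the last vertex of $L$ on $P_1[c,a]$. Then $b\ne a$, and $L(b,A]$ avoids $\tau$. Define the tight paths
\[
\bar L=P_1[s,b]\circ L[b,A],\qquad \bar R=P_2[B,q]\circ R[q,t].
\]
The path $\bar L$ avoids $R$, and $\bar R$ avoids $Z$.

If $\bar L$ met $\bar R$, then $L(b,A]$ and $P_2[B,q)$ would share a vertex $v$. Lemma~\ref{lem:rigid}(c) gives $d(B)<d(z)$, so a tight $s\to B$ path avoids $\tau$. Extending it by $P_2[B,v]\circ L[v,A]$ would contradict the claim.

Thus $\bar L$ avoids $\bar R$. By Lemma~\ref{lem:rigid}(c), $\bar L$ avoids $Z$. By Lemma~\ref{lem:rigid}(b), it then meets $R$, a contradiction.
\end{proof}

\subsection{The Algorithm}

For straight vertices $A\ne t$ and $c$, with a tight path from $c$ to $A$, let $S_{A,c}$ be the set of vertices $v$ for which there are disjoint tight $c\to A$ and $v\to t$ paths. Call $v$ \emph{feasible} if there are a tight $s\to A$ path through $c$ and a tight $v\to t$ path that are disjoint.

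\begin{mdframed}
\textbf{Algorithm $\textsf{NextSP}(G;s,t)$}
\begin{enumerate}[nosep]
\item For every such pair $(A,c)$:
\begin{enumerate}[label=(\roman*),nosep]
\item Delete all edges with tail in $S_{A,c}$ and all tight edges with head in $S_{A,c}$. Compute the distances $\Delta(v)$ from $A$ in the remaining graph.
\item Find a feasible $v$ that minimizes $\operatorname{val}(v)=d(A)+\Delta(v)+d(v,t)$.
\end{enumerate}
\item If no finite value was found, report that there is no solution. Otherwise take the best triple $(A,c,v)$. Let $K$ be its $A\to v$ path, and let $L$ and $R$ be tight $s\to A$ and $v\to t$ paths that show $v$ is feasible. Return $L[s,u]\circ K[u,v]\circ R$, where $u$ is the last vertex of $K$ on $L$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
\emph{Soundness.} Every vertex of $R$ belongs to $S_{A,c}$, so $K$ meets $R$ only in $v$. The output is therefore a path. It contains the last edge of $K$, which is not tight, so it is not a shortest path. Its length is at most $\operatorname{val}(v)$, because $d(u)\le d(A)$.

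\emph{Completeness.} Take the true $A$ and the vertex $c$ of Lemma~\ref{lem:vertex}. Then $S_{A,c}$ contains neither $A$ nor an internal vertex of $P_0$, so $P_0$ survives the deletions. The vertex $B$ is feasible, and $\operatorname{val}(B)\le w(P)$.

\emph{Running time.} By Lemma~\ref{lem:dag}(c), all sets $S_{A,c}$ with a fixed $A$ are found in $O(nm)$ time. Step~(i) takes $O(m\log n)$ time.

For Step~(ii), we test in $O(m)$ time whether a set $\mathcal B\subseteq S_{A,c}$ contains a feasible vertex. Fix a topological order of the tight DAG, and let $Y$ be the set of vertices of $S_{A,c}$ that come after $c$. Keep the vertices up to and including $c$, together with $Y$, and delete the edges with tail in $Y$. Add a new source with edges to $\mathcal B$ and a new sink with edges from $Y$. By Lemma~\ref{lem:dag}(b), we can test whether this DAG has disjoint paths from $s$ to $c$ and from the new source to the new sink.

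A feasible vertex of $\mathcal B$ gives such paths: cut its $s\to A$ path at $c$, and cut its path to $t$ at the first vertex after $c$. Conversely, suppose that such paths exist and that the second passes through $y\in Y$. Extend them by disjoint tight $c\to A$ and $y\to t$ paths. These use only $c$ and vertices after $c$, so the extended paths are still disjoint.

Sorting $S_{A,c}$ by $\operatorname{val}$ and running a binary search over prefixes now performs Step~(ii) with $O(\log n)$ tests. There are at most $n^2$ pairs $(A,c)$, so the total time is $O(n^2m\log n)$.
\end{proof}

\end{document}
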